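# Randomly perturbed polyhedra have polynomial diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Spielman and Teng that a polyhedron with Gaussian-perturbed constraints has expected graph diameter polynomial in the dimension, the number of constraints and $1/\sigma$. Earlier polynomial bounds in this model applied only to most pairs of vertices, or to vertices specified by objectives chosen before the perturbation.

## 1. Introduction

The diameter of a pointed polyhedron is the diameter of its graph of vertices and bounded edges. The empty polyhedron has diameter $0$. Let $n\ge d\ge2$, $0<\sigma\le1$, and $P=\{x\in\mathbb R^d:Ax\le b\}$, where $A$ has $n$ rows. There are two standard smoothed models.

* **General model.** Start from arbitrary data $(\bar A,\bar b)$ whose rows have norm at most $1$. Add independent $\mathcal N(0,\sigma^2)$ noise to every entry.
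* **Unit model.** Perturb only $\bar A$ in this way, and take $b=\mathbf 1$.

Spielman and Teng [ST04] conjectured that the expected diameter is polynomial in $n$, $d$ and $1/\sigma$. Vershynin [V07] restates the problem in the unit model. We prove it in both.

**Theorem 1.** There is an absolute constant $C$ such that, in both models and for all initial data,
$$\mathbb E\,\operatorname{diam}P\le (n/\sigma)^C .$$

No boundedness, feasibility or conditioning assumption is made. The exponent we obtain is very large. Our paths need not be monotone, and we do not claim a pivot rule that finds them.

### Previous results

* **Worst case.** Kalai and Kleitman [KK92] proved the bound $n^{\log_2d+2}$. After refinements by Todd and Sukegawa, Liu, Ge and Ye [LGY26] obtained $(n-d)^{\log_2O(d/\log^2d)}$. A counterexample to the worst-case polynomial Hirsch conjecture has recently been reported by OpenAI (see [CW26]). We do not use it.
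* **Objectives chosen in advance.** Smoothed shadow bounds [ST04, V09, DH20, HLZ25, BH25] give short expected paths between the maximizers of two objectives that are independent of the noise. The semi-random shadow bound of Bach and Huiberts [BH25] is $O(\sigma^{-1/2}d^{11/4}\log^{7/4}n+d^3\log^2n)$. These bounds do not control the farthest pair of vertices.
* **Most vertices.** In the unit model, Narayanan, Shah and Srivastava [NSS21] found, with high probability, a set of vertices that has diameter $\mathrm{poly}(n,d)/(\sigma^4\psi)$ and carries a $1-\psi$ fraction of a curvature measure.
* **Exponentially many constraints.** For uniformly random spherical constraints with $n\ge2^{\Omega(d)}$, Bonnet et al. [BDGHL21] bounded the diameter by $O(d^2n^{1/(d-1)}+d^54^d)$ with high probability.

To our knowledge, Theorem 1 is new even in the unit model with $\bar A=0$ and $n=3d$.

### Method

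A related argument is the smoothed analysis of zero-sum games by Anagnostides and Sandholm [AS24], which builds on [ST03]. They control an error bound through slacks and distances to spans attached to the support of the solution. They bound these quantities by conditioning on the support and using the slowly varying density of the remaining randomness. The result is convergence at rate $1-1/\mathrm{poly}$.

Like them, we bound least singular values through distances to spans (Lemma 3). Similar slack bounds also appear here, with the tight constraints of a face in place of the support. The difficulty is that a diameter bound concerns all supports at once, and some may be very badly conditioned. There are three steps.

1. Weakened slack and conditioning bounds do hold for all supports. They give convergence at rate $1-1/\mathrm{poly}$ from any vertex towards any other, where one move crosses a well-shaped face of codimension $\Omega(d)$ (Section 4).
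2. To cross such a face, we condition on it and release one tight constraint. This exposes fresh Gaussian noise. Either a short path appears, or the volume of the reachable normal cones grows by a large polynomial factor (Section 3). There are $\Omega(d)$ constraints to try, which pays for a union bound over all faces (Section 5).
3. Instances that are globally ill-conditioned and also have many vertices are too rare to affect the expectation (Section 6).

The dichotomy in step 2 is the main new ingredient. Volume growth of normal cones comes from Bonifas et al. [BDEHN14]. Raising the dimension one step at a time goes back to Borgwardt [B87]. Lengthening edges by a random right-hand side is due to Kelner and Spielman [KS06], and following a random objective through many scales appears in [DH16, BH25].

## 2. Cones and two lemmas

Until Section 7 we work with cones. Let $n\ge D\ge2$, and let $A$ have independent rows $a_j\sim\mathcal N(\bar a_j,\sigma^2I_D)$ with $\|\bar a_j\|\le1$. Put
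$$\mathcal C=\{z:Az\ge0\},\qquad \ell=\sum_ja_j,\qquad \Pi=\{z\in\mathcal C:\ell\cdot z=1\}.$$
Almost surely any $D$ rows are linearly independent. Then $\Pi$ is empty or a simple polytope of dimension $D-1$.

**Theorem 2.** $\mathbb E\operatorname{diam}\Pi\le(n/\sigma)^{C}$ for an absolute constant $C$.

We use the following notation.

* $B(v)$ is the set of constraints tight at a vertex $v$.
* $A_S$ is the submatrix with rows in $S$. We put $V_S=\ker A_S$ and $F_S=\Pi\cap V_S$.
* $\operatorname{vol}(A_S)$ is the volume of the parallelepiped spanned by these rows.
* $s_{\min}$ is the least singular value.
* The *dual basis* of $A_S$ consists of the vectors $u_i$ in its row span with $a_{i'}\cdot u_i=\delta_{ii'}$ for $i,i'\in S$. They satisfy $\|u_i\|\le1/s_{\min}(A_S)$.

Finally, define
$$\mu=\max_{\|z\|\le1}\min_j a_j\cdot z=\operatorname{dist}(0,\operatorname{conv}\{a_j\}),\qquad \rho=\min\{\mu,s_{\min}(A)\}.$$
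Almost surely $\rho>0$ whenever $\Pi\ne\emptyset$.

**Lemma 3.** Let $M$ be a $p\times q$ matrix, $p\ge q$, with independent Gaussian entries of variance $\sigma^2$ and arbitrary means. For $0<h\le p-q+1$,
$$\Pr[s_{\min}(M)\le x]\le q\,(x\sqrt q/\sigma)^{h}.$$

*Proof.* If $s_{\min}(M)\le x$, some column is within $x\sqrt q$ of the span of the others. Given the others, this distance is the norm of a Gaussian vector with $p-q+1$ independent coordinates. Each has absolute value at most $x\sqrt q$ with probability at most $\min\{1,x\sqrt q/\sigma\}$. ∎

The next lemma is a Crofton-type estimate. For an edge $E$ of a polytope, let $\Delta_E$ be the difference of its endpoints and $W_E$ its normal cone.

**Lemma 4.** Let $Y\subset\mathbb R^m$ be a polytope of any dimension whose points have norm at most $M$. Let $b\in\mathbb R^m$ and $0<t_0<t_1$. Let $g$ have independent Gaussian coordinates with arbitrary means and standard deviations at least $\tau$. Call $E$ *crossed* if $b+tg\in W_E$ for some $t\in[t_0,t_1]$. Then
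$$\mathbb E\sum_{E\text{ crossed}}\frac{\|\Delta_E\|^2}{|\Delta_E\cdot g|}\le\frac{M\sqrt m}{\tau}\log\frac{t_1}{t_0}.$$

*Proof.* Let $p_t$ be the density of $b+tg$. Fix $E$ and put $\nu=\Delta_E/\|\Delta_E\|$. If $\nu\cdot b=0$, then almost surely $E$ is not crossed. Otherwise, the map $(t,z)\mapsto g=(z-b)/t$ is injective on $[t_0,t_1]\times W_E$ and has Jacobian $t^{-m}|\nu\cdot g|$. In either case, $E$ contributes at most
$$\int_{t_0}^{t_1}\|\Delta_E\|\int_{W_E}p_t(z)\,dz\,dt .$$
Apply the divergence theorem in the normal cone $W_y$ of each vertex $y$, and sum:
$$\sum_E\|\Delta_E\|\int_{W_E}p_t=-\sum_y\int_{W_y}y\cdot\nabla p_t\le M\int\|\nabla p_t\|\le\frac{M\sqrt m}{\tau t}.$$
Now integrate over $t$. ∎

## 3. Adding one random dimension

Let $L\ge100$, $1\le k<m\le L$ and $T=L^{25}$. Let $\alpha$ be a fixed $m\times k$ matrix and $g\in\mathbb R^m$ a random vector. Define
$$Q=\{x:\alpha x\le\mathbf 1\},\qquad Q^+=\{(x,t):\alpha x\le\mathbf 1+tg,\ t\ge0\}.$$
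Assume:

* **(E1)** The rows $\alpha_j$ and the points of $Q$ have norm at most $L$.
* **(E2)** Every $(k+1)\times(k+1)$ minor of $[\alpha,\mathbf 1]$ has absolute value at least $e^{-L}$.
* **(E3)** The $g_j$ are independent Gaussians with means in $[-L,L]$ and standard deviations in $[1/L,L]$.

Identify $Q$ with the face $t=0$ of $Q^+$. A vertex of $Q$ with tight set $B$ has weight $w=|\det\alpha_B|$. A vertex of $Q^+$ with $t>0$ and tight set $J$ has weight $w^+(J)=|\det[\alpha_J,g_J]|$. The weight of a set of vertices is the sum of their weights.

**Lemma 5 (extension lemma).** Fix nonempty sets $U_1,U_2$ of vertices of $Q$. With probability at least $1-1/L$, one of the following holds.

* **(a)** $U_1$ is joined to $U_2$ by a polygonal path with at most $T$ segments, each contained in a face of $Q^+$ of dimension at most $2$.
* **(b)** For some $r\in\{1,2\}$, the vertices of $Q^+$ with $t>0$ within graph distance $T$ of $U_r$ have total weight at least $L\,w(U_r)$.

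*Proof.* Put $\eta=L^{-4}$ and $Q_t=\{x:\alpha x\le\mathbf 1+tg\}$. By (E2), $Q$ is simple. Also by (E2), almost surely $Q_\eta$ is simple and no point of $Q^+$ makes $k+2$ rows tight. The event $\mathcal E=\{\|g\|_\infty\le L^2\}$ has probability at least $1-1/(2L)$.

We will climb from each $U_r$ to the slice $Q_\eta$ with a fixed objective, and then cross the slice by changing the objective.

**Step 1: random objectives.** Let
$$X_r=\bigcup_{v\in U_r}\operatorname{conv}(\{0\}\cup\{\alpha_j:j\in B(v)\}).$$
These simplices lie in different normal cones, so $X_r$ has volume $w(U_r)/k!$. For $j\notin B(v)$, (E2) gives $w(v)(1-\alpha_j\cdot v)\ge e^{-L}$. Hence $w(v)\ge e^{-L}/(1+L^2)$.

Choose $c_r$ uniformly in $X_r$ and $\xi\sim\mathcal N(0,I_k)$, independently of each other and of $g$. A *wall* is a linear hyperplane spanned by rows of $\alpha$. Call $(c_1,c_2,\xi)$ *regular* if:

* $\|\xi\|\le L$;
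* all three vectors are at distance at least $e^{-2L^2}$ from every wall;
* the rays $c_r+\tau\xi$, $\tau\ge0$, avoid every subspace spanned by at most $k-2$ rows.

The first condition fails with probability at most $1/100$. There are at most $2^L$ walls. Each of the three vectors is within $\delta$ of a given wall with probability at most
$$2\delta(2L)^{k-1}k!\,(1+L^2)e^L\le\delta e^{L^2}.$$
The last condition holds almost surely. So the triple is regular with probability at least $0.95$.

**Step 2: climbing.** Suppose $\mathcal E$ holds and $c\in X_r$ lies on no wall. For $0\le t\le\eta$, consider the dual pair
$$\max\{c\cdot x:x\in Q_t\}=\min\{(\mathbf 1+tg)\cdot y:\ y\ge0,\ \alpha^{\mathsf T}y=c\}.$$
Some dual feasible point has $\|y\|_1\le1$, and $|tg_j|\le L^{-2}$. Every dual optimum therefore satisfies
$$\|y\|_1\le\frac{1+L^{-2}}{1-L^{-2}}\le1+\frac1L. \tag{1}$$

The rows in the support of $y$ span $\mathbb R^k$, since $c$ is on no wall. By complementary slackness the maximizer $x(t)$ is unique, and hence continuous in $t$. The point $(x(t),t)$ starts in $U_r$ and moves along edges of $Q^+$. Call this path the *climb* of $c$.

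A *breakpoint* is a point of the climb at which a set $J$ of $k+1$ rows is tight. Let $h\in\mathbb R^J$ be the cofactor vector of $\alpha_J$, so that $\alpha_J^{\mathsf T}h=0$ and $|h_j|=|\det\alpha_{J\setminus j}|$. Tightness gives $h\cdot(\mathbf 1+tg_J)=0$, whereas $|h\cdot\mathbf 1|\ge e^{-L}$. Thus $w^+(J)=|h\cdot g_J|>0$, and the breakpoint is a vertex of $Q^+$. By Hadamard's inequality,
$$t=\frac{|h\cdot\mathbf 1|}{w^+(J)}\ge e^{-L}(2L^2)^{-L}\ge e^{-L^2}.$$

The function $h\cdot(\mathbf 1+tg_J)$ changes sign here, so the optimal bases just before and after the breakpoint are different $k$-subsets of $J$. Let $y^-,y^+$ be their dual solutions. Then $\Delta=y^+-y^-$ is a nonzero multiple of $h$. Define the *score* of the breakpoint to be
$$\frac{\|\Delta\|^2}{|\Delta\cdot g|}=\frac{\|\Delta\|\,\|h\|}{w^+(J)}. \tag{2}$$

At the breakpoint, the dual optimal set is the segment $[y^-,y^+]$. By (1), this is an edge of
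$$Y_c=\{y\ge0:\alpha^{\mathsf T}y=c,\ \|y\|_1\le2\},$$
a polytope that does not depend on $g$. Different breakpoints give different edges. Let $Z(c)$ be the total score of the climb. Lemma 4, applied to $-Y_c$ with $b=\mathbf 1$, gives
$$\mathbb E_g[Z(c)1_{\mathcal E}]\le2\sqrt m\cdot L\cdot L^2\le L^4. \tag{3}$$

**Step 3: crossing the slice.** Fix a regular triple. As $\tau$ goes from $0$ to $\infty$, the maximizers of $c_r+\tau\xi$ over $Q_\eta$ trace an edge path. It runs from the end of the climb of $c_r$ to the maximizer of $\xi$. Let $K_r$ be its number of edges.

Let $\mathcal I$ be the family of $(k-1)$-sets $I$ of independent rows whose cone meets the ray $c_r+\tau\xi$. This family does not depend on $g$. By regularity, all these meetings have $e^{-3L^2}\le\tau\le e^{3L^2}$. The number $K_r$ counts the $I\in\mathcal I$ for which
$$G_I(g)=\{x\in Q_\eta:\alpha_Ix=\mathbf 1+\eta g_I\}$$
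is nonempty. Let $K_r'$ count those for which $G_I(g)$ has length at least $L^{-11}$.

Suppose $g\in\mathcal E$ and $G_I(g)\neq\emptyset$. Add $L^{-6}$ to every $g_j$ with $j\notin I$. This relaxes these constraints by $L^{-10}$, so the new $G_I$ has length at least $L^{-11}$. The shifted vector lies in $\mathcal E'=\{\|g\|_\infty\le2L^2\}$. The logarithm of the density drops by at most $mL^2(2L^{-4}+L^{-12})\le1$. Summing over $I\in\mathcal I$ gives
$$\mathbb E_g[K_r1_{\mathcal E}]\le3\,\mathbb E_g[K'_r1_{\mathcal E'}].$$

Now fix $c_r$ and $g\in\mathcal E'$, and apply Lemma 4 to $Q_\eta\subset2Q$ with random vector $\xi$. For a regular triple, each edge counted by $K'_r$ contributes at least $L^{-12}$ to the sum in that lemma. Hence
$$\mathbb E[K_r1_{\mathcal E}1_{\rm regular}]\le3L^{12}\cdot2L\sqrt k\cdot6L^2\le L^{17}. \tag{4}$$

**Step 4: the dichotomy.** Put $\Xi=Z(c_1)+Z(c_2)+K_1+K_2$ for regular triples, and $\Xi=0$ otherwise. By (3), (4) and Markov's inequality, with probability at least $1-1/L$ we have $g\in\mathcal E$ and $\mathbb E[\Xi\mid g]\le8L^{18}$. Fix such a $g$. With probability at least $0.85$, the triple is regular and $\Xi\le L^{19}$. Call such triples *good*.

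Call a breakpoint *light* if its score is below $L^{-5}$. The two climbs of a good triple have at most $L^{24}$ breakpoints that are not light.

If some good triple has no light breakpoint, its two climbs and two slice paths prove (a). Indeed, each edge of $Q_\eta$ lies in a face of $Q^+$ of dimension at most $2$.

Otherwise there is an $r$ such that, for at least a $0.4$ fraction of $c\in X_r$, the climb reaches a light breakpoint within $T$ edges. We bound the volume of the set of $c$ for which a given vertex $J$ is a light breakpoint.

For such a $c$, we have $c=\alpha^{\mathsf T}y^-$, where $y^-$ is supported on $J\setminus j$ for some $j$. Some coordinate $i\in J\setminus j$ vanishes in $y^+$. By (2),
$$y_i^-\le\|\Delta\|<\delta_J:=L^{-5}w^+(J)/\|h\|.$$
For fixed $i,j$, the nonnegative vectors on $J\setminus j$ that satisfy this inequality and (1) have volume at most
$$\delta_J\frac{(1+1/L)^{k-1}}{(k-1)!}\le\frac{3k\delta_J}{k!}.$$
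The map $y^-\mapsto c$ multiplies volume by $|h_j|\le\|h\|$. There are $k(k+1)$ pairs $i,j$, so the volume in question is at most $3L^{-2}w^+(J)/k!$.

Summing over the vertices $J$ with $t>0$ within distance $T$ of $U_r$ gives
$$0.4\,w(U_r)\le3L^{-2}\sum_Jw^+(J).$$
This implies (b). ∎

## 4. A chain of well-shaped faces

In Sections 4 and 5, assume $D\ge30$, fix $N\ge\max\{100,n,1/\sigma\}$, and put $\varepsilon=N^{-50}$. Let $\mathcal G$ be the event that:

* **(G1)** $\|a_j\|\le N$ for all $j$;
* **(G2)** every $D\times D$ minor of $A$ has absolute value at least $N^{-10D}$;
* **(G3)** $s_{\min}(A_I)\ge\varepsilon$ whenever $1\le|I|\le0.9D$ or $|I|>1.1D$.

**Lemma 6.** $\Pr[\mathcal G^c]\le3N^{-3D}$.

*Proof.* By Gaussian concentration, (G1) fails with probability at most $ne^{-N^2/3}\le N^{-3D}$.

The absolute value of a minor is the product of the distances from each row to the span of the preceding rows. Conditionally, each distance is at least $|X|$ for a Gaussian $X$ of variance $\sigma^2$, and $\mathbb E|X|^{-1/2}\le3\sigma^{-1/2}\le N$. So $\mathbb E|\det|^{-1/2}\le N^D$. By Markov's inequality and a union bound, (G2) fails with probability at most $N^DN^DN^{-5D}$.

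For (G3), it suffices to treat $|I|=\lfloor0.9D\rfloor$ and $|I|=\lfloor1.1D\rfloor+1$. Lemma 3 bounds the failure probability by $2N^{1.1D+1}\cdot N(N^{-48})^{0.1D}\le N^{-3D}$. ∎

If $\mathcal G$ holds and $\rho\ge1/N$, then
$$\|z\|/N\le\ell\cdot z=\|Az\|_1\le N^2\|z\|\qquad(z\in\mathcal C). \tag{5}$$

Call $S$ *fat* if $0.4D\le|S|\le0.9D$ and some unit vector $z\in V_S$ has $a_j\cdot z\ge N^{-217}$ for all $j\notin S$.

**Lemma 7.** Suppose $\mathcal G$ holds and $\rho\ge1/N$. Any two vertices of $\Pi$ are joined by a sequence of at most $N^{108}$ vertices in which each consecutive pair lies in some $F_S$ with $S$ fat.

*Proof.* Put $\delta=N^{-53}$, $\gamma=N^{-54}$ and $\theta=N^{-105}$. For a vertex $v$, let $W(v)=\{j:a_j\cdot v<\delta\}$. By (5), $\|A_{W(v)}v\|<\delta\sqrt n\le\varepsilon\|v\|$. So (G3) gives
$$|W(v)|\le1.1D. \tag{6}$$

Let $v^*$ be the target vertex and $c=\sum_{j\in B(v^*)}a_j$. Then $0\le c\cdot z\le1$ on $\Pi$, and $c\cdot v^*=0$. Since $\mu\ge1/N$, some $z^\circ\in\Pi$ has all $a_j\cdot z^\circ\ge N^{-3}$. The point $z^*=(1-\gamma)v^*+\gamma z^\circ$ has $c\cdot z^*\le\gamma$ and all $a_j\cdot z^*\ge N^{-57}$.

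**Claim.** Let $v$ be a vertex and $R\subset B(v)$ with $|R|=\lceil0.8D\rceil$. There are a fat $S\subset R$ and a point $x\in F_S$ with
$$c\cdot x\le(1-\theta)\,c\cdot v+\theta\gamma .$$

Let $(u_i)$ be the dual basis of $A_R$. For $\lambda\in\mathbb R^R$, put
$$z(\lambda)=z^*+\sum_{i\in R}(\lambda_i-a_i\cdot z^*)u_i .$$
Consider the polytope of all $\lambda\ge0$ at which
$$\sum_i\lambda_i,\qquad \ell\cdot z(\lambda),\qquad c\cdot z(\lambda),\qquad a_j\cdot z(\lambda)\quad(j\in W(v)\setminus R)$$
take the same values as at $\lambda=A_Rz^*$. By (6), there are at most $0.3D+3$ equations. Take a vertex $\lambda$ of this polytope. Its zero set $S$ has size at least $0.5D-3\ge0.4D$. Since $\sum_i\lambda_i\le1$, we have $\|z(\lambda)\|\le N+2/\varepsilon\le3N^{50}$.

Set $x=(1-\theta)v+\theta z(\lambda)$. Then:

* for $i\in R$, $a_i\cdot x=\theta\lambda_i$;
* for $j\in W(v)\setminus R$, $a_j\cdot x\ge\theta N^{-57}=N^{-162}$;
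* for $j\notin W(v)$, $a_j\cdot x\ge\delta/2-3\theta N^{51}\ge N^{-162}$.

So $x\in F_S$, and $c\cdot x$ satisfies the required bound. The vector $x'=x+N^{-215}\sum_{i\in R\setminus S}u_i$ lies in $V_S$ and has norm at most $2N$. It satisfies $a_j\cdot x'\ge N^{-215}$ for all $j\notin S$. Thus $S$ is fat, which proves the claim.

Apply the claim repeatedly, each time moving to a vertex of $F_S$ that minimizes $c\cdot z$. After $l$ moves, $c\cdot v\le\gamma+(1-\theta)^l$. Within $N^{107}$ moves we reach a vertex with $c\cdot v\le2\gamma<\delta$.

Both $B(v)$ and $B(v^*)$ then lie in $W(v)$. By (6), they share at least $0.9D-2\ge0.8D$ elements. A last application of the claim, with $R$ inside this intersection, gives a fat $S$ with $v,v^*\in F_S$. ∎

## 5. Crossing a fat face

Put $L=N^{6300}$, $T=L^{25}$ and $\kappa=N^{-271}$.

**Lemma 8.** Outside an event of probability at most $N^{-3D}$, the following holds. If $\mathcal G$ holds, $\rho\ge1/N$ and $R$ is any fat set, then any two vertices of $F_R$ are at distance at most $3NT$ in $\Pi$.

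*Proof.* A *state* is a tuple $(B_1,B_2,R,S)$ of index sets with
$$|B_1|=|B_2|=D-1,\qquad S\subset R\subset B_1\cap B_2,\qquad |S|\ge0.3D.$$
There are at most $n^{2D}4^D\le N^{3D}$ states. A state is *valid* if $\mathcal G$ holds, $\rho\ge1/N$, $R$ is fat, and $B_r=B(v_r)$ for vertices $v_1,v_2$. Let $U_r(S)$ be the set of vertices within distance $|R\setminus S|\,T$ of $v_r$ in the graph of $F_S$.

Steps 1–3 are deterministic and concern a valid state.

**Step 1: a potential.** Let $z_R$ be the unique maximizer of $\min_{j\notin R}a_j\cdot z$ over the unit ball of $V_R$. Put $s_j=a_j\cdot z_R$ for $j\notin R$ and $s_j=\kappa$ for $j\in R$. Define
$$\Omega(v)=\frac{\operatorname{vol}(A_{B(v)})}{\prod_{j\in B(v)}s_j},$$
and extend $\Omega$ additively to sets. It does not depend on $S$.

We have $\kappa\le s_j\le N$. By (G1) and (G2), $N^{-10D-1}\le\operatorname{vol}(A_{B(v)})\le N^D$. So every nonempty vertex set $U$ satisfies
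$$N^{-12D}\le\Omega(U)\le N^{273D}. \tag{7}$$

**Step 2: coordinates.** Let $(u_i)$ be the dual basis of $A_R$, and put
$$\hat z=z_R+\kappa\sum_{i\in R\setminus S}u_i\in V_S,\qquad \hat s_j=a_j\cdot\hat z\quad(j\notin S).$$
For $j\in R\setminus S$ we have $\hat s_j=s_j$. For $j\notin R$ we have $|\hat s_j-s_j|\le N^{-219}\le s_j/(2n)$. Hence, for every $J$ disjoint from $S$,
$$\tfrac12\le\prod_{j\in J}\hat s_j/s_j\le2. \tag{8}$$

Let $H=V_S\cap\ell^\perp$, which has dimension $k=D-|S|-1\ge1$. For the $m=n-|S|>k$ indices $j\notin S$, set $\alpha_j=\operatorname{proj}_H(a_j)/\hat s_j$. Use orthonormal coordinates on $H$. The map $x\mapsto\hat z-x$ identifies $Q=\{x\in H:\alpha x\le\mathbf 1\}$ with a positive multiple of $F_S$.

We have $\|\alpha_j\|\le N^{273}$. By (5), the points of $Q$ have norm at most $N^4$. This gives (E1). For $|J|=k+1$,
$$|\det[\alpha_J,\mathbf 1]|=\frac{|\det A_{J\cup S}|}{\operatorname{vol}(A_S)}\cdot\frac{\operatorname{dist}(\hat z,H)}{\prod_{j\in J}\hat s_j}\ge N^{-300D}\ge e^{-L},$$
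where we used $\operatorname{dist}(\hat z,H)\ge\ell\cdot\hat z/\|\ell\|\ge\kappa/(2N^2)$. This gives (E2).

Let $(f_i)_{i\in S}$ be the dual basis of $A_S$. For $i\in S$, put
$$g^{(i)}_j=a_j\cdot f_i/\hat s_j\qquad(j\notin S),$$
and let $Q_i^+$ be the extension of $Q$ by $g^{(i)}$. The map
$$(x,t)\mapsto\hat z-x+tf_i$$
identifies $Q^+_i$ with a section of the cone $\mathcal C\cap V_{S\setminus i}$ by an affine hyperplane that misses the origin. Each face of $Q_i^+$ therefore corresponds to a face of $F_{S\setminus i}$ of the same dimension, and inclusions are preserved.

**Step 3: comparing weights.** Put $\Gamma=\operatorname{vol}(A_S)/\kappa^{|S|}$, and let $\nu$ be a unit normal to $H$ in $V_S$. For a vertex $v$ of $F_S$,
$$w(v)\prod_{j\in B(v)\setminus S}\hat s_j=\frac{\operatorname{vol}(A_{B(v)})}{\operatorname{vol}(A_S)}\cdot\frac{|\nu\cdot v|}{\|v\|}.$$
The last factor is the Jacobian of the projection from $V_S\cap v^\perp$ to $H$. It is at least $N^{-3}$ by (5). With (8), this gives
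$$\Omega(v)\le2N^3\,\Gamma\,w(v). \tag{9}$$

A vertex of $Q_i^+$ with $t>0$ and tight set $J$ corresponds to a vertex $v'$ with $B(v')=J\cup(S\setminus i)$. Orthogonal projection from $V_{S\setminus i}$ to $H\oplus\mathbb Rf_i$ does not increase volume, and $\operatorname{vol}(A_{S\setminus i})=\|f_i\|\operatorname{vol}(A_S)$. Therefore
$$w^+(J)\prod_{j\in J}\hat s_j\le\|f_i\|\frac{\operatorname{vol}(A_{B(v')})}{\operatorname{vol}(A_{S\setminus i})}=\frac{\operatorname{vol}(A_{B(v')})}{\operatorname{vol}(A_S)}.$$
With (8), this gives
$$\Omega(v')\ge\tfrac12\kappa\,\Gamma\,w^+(J). \tag{10}$$

**Step 4: some release succeeds.** Fix a state, without conditioning on its validity. Relabel so that $S=\{1,\dots,p\}$. For $0\le i\le p$, put $E_i=V_S+\operatorname{span}(f_1,\dots,f_i)$. Let $\mathcal F_i$ be the $\sigma$-algebra generated by $A_S$ and the projections of all other rows onto $E_i$.

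The objects $z_R,\hat z,H,Q,U_1(S),U_2(S)$, when defined, are determined by $\mathcal F_0$. For $\hat z$, note that each $u_i$ with $i\in R\setminus S$ lies in $V_S$. It is characterized there by orthogonality to $V_R$ and by its inner products with the rows in $R\setminus S$. The vector $g^{(i)}$ is determined by $\mathcal F_i$.

Write $f_i=f_i'+f_i''$ with $f_i'\in E_{i-1}$ and $f_i''\perp E_{i-1}$. Given $\mathcal F_{i-1}$, the $g^{(i)}_j$ are independent Gaussians with
$$\text{mean }\ \frac{a_j\cdot f_i'+\bar a_j\cdot f_i''}{\hat s_j},\qquad\text{standard deviation }\ \frac{\sigma\|f_i''\|}{\hat s_j}.$$
Since $a_i\perp E_{i-1}$, we have $a_i\cdot f_i''=1$. For a valid state, it follows that $1/N\le\|f_i''\|\le\|f_i\|\le1/\varepsilon$. The means are then at most $N^{323}$ in absolute value, and the standard deviations lie in $[N^{-4},N^{323}]$. So (E3) holds for the conditional law.

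Let $\mathcal H_i\in\mathcal F_{i-1}$ be the event that the objects above are defined and that (E1)–(E3) hold for this conditional law. Say that *trial $i$ fails* if $\mathcal H_i$ holds but neither conclusion of Lemma 5 holds for $Q_i^+,U_1(S),U_2(S)$. This event belongs to $\mathcal F_i$, and its probability given $\mathcal F_{i-1}$ is at most $1/L$. So all $p$ trials fail with probability at most $L^{-0.3D}$.

Validity implies every $\mathcal H_i$. Hence, outside an event of probability at most $N^{3D}L^{-0.3D}\le N^{-3D}$, every valid state has an $i\in S$ for which (a) or (b) holds.

**Step 5: iteration.** Work outside this event and start with $S=R$. Whenever (b) holds for some $i$, replace $S$ by $S\setminus i$. Neither set $U_r$ shrinks. By (9) and (10), for one of them,
$$\Omega(U_r(S\setminus i))\ge\frac{\kappa L}{4N^3}\,\Omega(U_r(S))\ge N^{6000}\,\Omega(U_r(S)).$$

The state remains valid while $|R\setminus S|<0.1D$. After $\lceil0.1D\rceil$ such steps, the product $\Omega(U_1)\Omega(U_2)$ would have grown by a factor of at least $N^{600D}$. By (7), it can grow by at most $N^{570D}$. So (a) occurs earlier.

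Conclusion (a) gives a sequence of at most $T$ faces of $\Pi$, each of dimension at most $2$, leading from $U_1(S)$ to $U_2(S)$. Consecutive faces intersect, so they share a vertex. Each has at most $n$ edges. Hence $\operatorname{dist}(v_1,v_2)\le2DT+nT\le3NT$. ∎

Lemmas 6–8 give the following.

**Proposition 9.** There is an absolute integer $C_0$ such that, for $D\ge30$ and $N\ge\max\{100,n,1/\sigma\}$,
$$\Pr[\rho\ge1/N\ \text{ and }\ \operatorname{diam}\Pi>N^{C_0}]\le N^{-2D}.$$

## 6. Ill-conditioned cones

The probability that $0<\rho\le x$ can be of order $x$, so Proposition 9 alone does not bound the expectation. The tail is much smaller for instances with many vertices.

**Lemma 10.** For each integer $q\ge2$ there is a constant $C_q$ such that, for $0<x<1$,
$$\Pr[\rho\le x\text{ and }\Pi\text{ has more than }(n+1)^{4q}\text{ vertices}]\le(n/\sigma)^{C_q}x^{q/3}.$$

*Proof.* Let $\lesssim$ hide factors $(n/\sigma)^{O_q(1)}$. There are at most $\binom n{D-1}$ vertices, so we may assume $\min\{D,n-D\}>2q$. Lemma 3 then gives $\Pr[s_{\min}(A)\le x]\lesssim x^q$. It remains to treat $0<\mu\le x$.

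The point of $\operatorname{conv}\{a_j\}$ nearest the origin lies in the convex hull of a set $B_0$ of at most $D$ rows. If $|B|=D-1$ and $|B\setminus B_0|<2q$, then $|B_0\setminus B|\le2q$. There are at most $(n+1)^{4q}$ such sets $B$. So some vertex is tight on a set $J$ of $2q$ rows outside $B_0$. Deleting these rows does not change $\mu$.

At a cost of a factor $n^{2q}$, fix $J$. Let $\mu_J$ be the value of $\mu$ for the rows outside $J$, and let
$$Z=\{z:\|z\|\le1,\ a_j\cdot z\ge0\text{ for all }j\notin J\}.$$
We must bound the probability that $\mu_J\le x$ and $Z$ contains a unit vector $v$ with $A_Jv=0$. Put $\lambda=x^{1/3}/2$.

**Case 1: $Z$ lies within distance $\lambda$ of a $(q-1)$-dimensional subspace $E$.** Condition on the rows outside $J$ and fix such an $E$. The restrictions $A_J|_E$ and $A_J|_{E^\perp}$ are independent. The existence of $v$ implies
$$s_{\min}(A_J|_E)\le2\lambda\,\|A_J|_{E^\perp}\|.$$
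By Lemma 3, this has probability $\lesssim\lambda^q\,\mathbb E\|A_J\|^q\lesssim x^{q/3}$.

**Case 2: there is no such subspace.** Choose $z_1,\dots,z_q\in Z$ spanning a parallelepiped of maximum volume. Each is at distance at least $\lambda$ from the span of the others. The matrix with these columns therefore has least singular value at least $\lambda/\sqrt q$.

By Cauchy–Binet, some projection $\pi$ onto $q$ coordinates, restricted to their span, has determinant at least $D^{-q/2}$ in absolute value. Its singular values are at most $1$, so all are at least $D^{-q/2}$. The standard $q$-simplex contains a ball of radius $1/(2q)$, and $Z\supset\operatorname{conv}(0,z_1,\dots,z_q)$. So $\pi Z$ contains a ball of radius $2r$, where
$$r=\lambda/(4q^{3/2}D^{q/2}).$$
At a cost of a factor $D^q$, fix $\pi$.

Let $p$ be the average of the noise vectors $a_j-\bar a_j$ over $j\notin J$. It is independent of $(a_j-p)_{j\notin J}$. Condition on these differences and on the coordinates of $p$ outside $\pi$. The remaining variable $\zeta=\pi p$ has density at most $(\sqrt n/\sigma)^q$. Let $\Theta$ be the set of $\zeta$ for which $\mu_J(\zeta)\le x$ and $\pi Z(\zeta)$ contains a ball of radius $2r$.

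For $\zeta,\zeta'\in\Theta$ and $z\in Z(\zeta)$,
$$(\zeta'-\zeta)\cdot\pi z\le\min_{j\notin J}a_j(\zeta')\cdot z\le x.$$
Adding the symmetric inequality for $z'\in Z(\zeta')$ gives
$$(\zeta'-\zeta)\cdot(\pi z-\pi z')\le2x.$$
Consequently, if $\pi Z(\zeta)$ and $\pi Z(\zeta')$ contain a common ball of radius $r$, then $\|\zeta-\zeta'\|\le x/r$.

Consider the pairs $(\zeta,y)$ such that $\zeta\in\Theta$ and $\pi Z(\zeta)$ contains the ball of radius $r$ about $y$. Let $\omega_q$ be the volume of the unit ball. For each $\zeta\in\Theta$, the admissible $y$ have volume at least $\omega_qr^q$. Each such $y$ lies in the unit ball, and its admissible $\zeta$ have volume at most $\omega_q(x/r)^q$. By Fubini's theorem,
$$\operatorname{vol}\Theta\le\omega_q(x/r^2)^q\lesssim x^{q/3}.$$
Multiplying by the density bound completes the proof. ∎

**Proof of Theorem 2.** If $D<30$, there are at most $n^{29}$ vertices. Otherwise, put $q=3C_0+3$ and $N_i=2^i\cdot100n/\sigma$ for $i\ge0$. Classify nonempty instances by the least $i$ with $\rho\ge1/N_i$. For $i\ge1$ this forces $\rho<2/N_i$. The diameter is always at most $n^D$, so Proposition 9 and Lemma 10 give
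$$\mathbb E\operatorname{diam}\Pi\le(n+1)^{4q}+N_0^{C_0}+\sum_{i\ge1}N_i^{C_0}\Big(\frac n\sigma\Big)^{C_q}\Big(\frac2{N_i}\Big)^{C_0+1}+n^D\sum_{i\ge0}N_i^{-2D}.$$
Both series are geometric, and the last term is at most $1$. The total is $(n/\sigma)^{O(1)}$. ∎

## 7. Proof of Theorem 1

Put $D=d+1$. For a vector $r\in\mathbb R^D$ and an $n\times D$ matrix $X$, let $\mathcal D(r,X)$ be the diameter of the cross-section of $\{z:r\cdot z\ge0,\ Xz\ge0\}$. In every distribution below, any $D$ of these $n+1$ rows are almost surely linearly independent.

**Homogenization.** Take $r=e_D$ and $X=[-A,b]$. If $P\ne\emptyset$, the cross-section is a simple $d$-polytope. The graph of $P$ is obtained from its graph by deleting the vertices of the facet $z_D=0$, if that facet is present.

Map each deleted vertex to its unique neighbor outside the facet, and fix all other vertices. An edge inside the facet lies in a $2$-face that meets the facet in exactly that edge. The rest of this polygon joins the images of the two endpoints in at most $n$ steps. Hence
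$$\operatorname{diam}P\le n\,\mathcal D(e_D,[-A,b]). \tag{11}$$

It remains to deal with the entries that carry no noise.

**A density comparison.** Let $X\in\mathbb R^p$, $p\le2n^2$, have independent Gaussian coordinates with standard deviations in $[\tau,1]$, and let $\|\mathbb EX\|\le2n$. Put $M=100n^2$ and $\gamma=\tau^2/(10pM^2)$. If $\Lambda$ is a linear map with $\|\Lambda-I\|\le\gamma$, and $0\le f\le(n+1)^n$, then
$$\mathbb Ef(X)\le1+2\,\mathbb Ef(\Lambda^{-1}X). \tag{12}$$

To see this, let $\varphi$ be the density of $X$. The density of $\Lambda^{-1}X$ is $|\det\Lambda|\,\varphi(\Lambda y)$. For $\|y\|\le M$, its ratio to $\varphi(y)$ is at least $\exp(-2p\gamma-3\gamma M^2/\tau^2)\ge1/2$. Moreover, $\Pr[\|X\|>M]\le(n+1)^{-n}$ by Gaussian concentration.

**Adding noise to $b$.** In the unit model, let $b'$ have independent $\mathcal N(1,\tau_1^2)$ entries. Let $\Lambda$ multiply row $j$ of $A$ by $b_j'$. For a suitable $\tau_1=(\sigma/n)^{O(1)}$, the hypothesis of (12) holds with probability at least $1/2$ over $b'$. Positive row scalings do not change the cone, so
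$$\mathbb E\,\mathcal D(e_D,[-A,\mathbf 1])\le1+4\,\mathbb E\,\mathcal D(e_D,[-A,b']).$$
In both models, we may thus assume that all entries of $X=[-A,b]$ have standard deviation at least $(\sigma/n)^{O(1)}$.

**Adding noise to $e_D$.** Let $\xi$ be a standard Gaussian vector, and put $r=e_D+\tau_2\xi$ and $G=I+\tau_2e_D\xi^{\mathsf T}$. Since $e_D^{\mathsf T}G=r^{\mathsf T}$, a change of coordinates gives $\mathcal D(e_D,XG^{-1})=\mathcal D(r,X)$. Apply (12) with $\Lambda X=XG$ and a suitable $\tau_2=(\sigma/n)^{O(1)}$. As before,
$$\mathbb E\,\mathcal D(e_D,X)\le1+4\,\mathbb E\,\mathcal D(r,X).$$

**Conclusion.** The entries of $(r,X)$ are now independent Gaussians with standard deviations in $[\tau,1]$, where $\tau=(\sigma/n)^{O(1)}$. The row means have norm at most $2$. Split each noise term into a part of variance $\tau^2$ and an independent remainder, and condition on the remainders.

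Let $K$ be the maximum of $1$ and the norms of the conditional row means. After dividing all rows by $K$, Theorem 2 bounds the conditional expectation of $\mathcal D(r,X)$ by $((n+1)K/\tau)^C$. Since $\mathbb EK^C\le n^{O(1)}$, we get $\mathbb E\,\mathcal D(r,X)\le(n/\sigma)^{O(1)}$. Together with (11), this proves Theorem 1. ∎
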